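\documentclass[letterpaper, DIV=11]{scrartcl}

\usepackage{amssymb, amsthm, mathtools, cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\nn}{{\mathbb{N}}}
\newcommand{\cp}{{\mathbb{C}_+}}
\newcommand{\ee}{{\mathbb{E}}}
\newcommand{\pp}{{\mathbb{P}}}
\newcommand{\rect}{{\mathcal{R}}}
\newcommand{\mm}{{\mathfrak{m}}}
\newcommand{\hs}{{\mathrm{HS}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}

\begin{document}
\title{\raggedright The Full Phase Diagram of the Ultrametric Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We determine the spectral type of the ultrametric random operator, whose independent Gaussian entries have variances of order $2^{-(2+c)d(x,y)}$ in the hierarchical metric $d$. The spectrum is purely absolutely continuous for $-1<c<0$, purely singular continuous for $c=0$, and pure point for $c>0$. In finite volumes, we prove complete delocalization and Wigner-Dyson-Mehta statistics for every $c<0$. For every $c>0$, we prove localization of the whole spectrum with the optimal decay exponent and Poisson statistics at every energy. At $c=0$, the typical local density of states lies between two nontrivial powers of the spectral scale. The main new tool is a lower Wegner estimate that holds with exponentially high probability down to the scale of the eigenvalue spacing.
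\bigskip

\section{Introduction}
Random matrices whose entries decay like a power of the distance are expected to have an Anderson transition even in one dimension, driven by the decay exponent~\cite{MFDQS}. Most rigorous results on the delocalized side depend on a large parameter. This is true of the work of Yau and Yin on band matrices~\cite{YY}. It is also true of the work of Fan, Yang and Yin on power-law band matrices~\cite{FYY}, where, outside the mean-field range of exponents, the bandwidth must be a positive power of the matrix size. The ultrametric ensemble of Fyodorov, Ossipov and Rodriguez~\cite{FOR} is the hierarchical counterpart of the power-law model with bandwidth of order one. This paper establishes its phase diagram for all values of the exponent.

Let $N_r=2^r$ and cut $\nn=\{1,2,\dots\}$ into consecutive blocks of length $N_r$. We write $B_r(x)$ for the block containing $x$, and set $B_r=B_r(1)$ and $d(x,y)=\min\{r: y\in B_r(x)\}$. The layer $\Phi_r$ is the direct sum over these blocks of GOE matrices with entry variances $(1+\delta_{xy})/N_r$. All blocks of all layers are independent. For $c\in\rr$ we put
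\[
t_r=2^{-(1+c)r},\qquad H_{n,m}=\sum_{r=0}^m\sqrt{t_r}\,1_{B_n}\Phi_r1_{B_n},\qquad H_n=H_{n,n}.
\]
Thus $H_{n,m}$ is a direct sum of $2^{n-m}$ independent copies of the ultrametric ensemble $H_m$. In~\cite{SW18}, $H_n$ is divided by the constant $Z_n$ given by $Z_n^2=\sum_{r\le n}t_r(1+N_r^{-1})$. As in~\cite{SW19}, we omit this factor for $c>-1$, where it has a finite limit. In that range there is also an infinite-volume operator
\[
H=\sum_{r=0}^\infty\sqrt{t_r}\,\Phi_r \qquad\text{on } \ell^2(\nn).
\]
The diagonal entries of $H$ and $H_n$ have variance in $[2,4]$, and the off-diagonal variances satisfy
\begin{equation}\label{eq:variance}
N_{d(x,y)}^{-2-c}\le s_{xy}\le 2N_{d(x,y)}^{-2-c}.
\end{equation}
Since $\ee\|1_{B_r\setminus B_{r-1}}H1_{B_{r-1}}\|\le C\sqrt{t_r}$ is summable, $H$ is a bounded perturbation of a direct sum of finite matrices. It is therefore almost surely essentially self-adjoint on the finitely supported functions, and it is the strong resolvent limit of $H_n$. We denote the spectral measure of $\delta_x$ by $\mu_x$ and its Stieltjes transform by $G(x;z)$. The laws of $H$ and $H_n$ are invariant under the isometries of $d$, which act transitively on the pairs of sites at any given distance.

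The prediction of~\cite{FOR} is that the eigenfunctions are localized for $c>0$, extended for $c<0$, and critical at $c=0$. The rigorous results so far are due to von Soosten and Warzel. In~\cite{SW18} they proved that for $c>0$ the level statistics are Poisson at Lebesgue points of the density of states, and that eigenfunctions in small mesoscopic windows concentrate on a vanishing fraction of the volume. They also obtained delocalization and GOE statistics for $c<-1$. In~\cite{SWsing} they excluded absolutely continuous spectrum for $c>1$. In~\cite{SW19} they reached the range $-1<c<-1/2$, where they proved delocalization, GOE statistics and H\"older continuity of the measures $\mu_x$ on intervals where the averaged density of states is bounded below. The existence of such intervals and the range $-1/2\le c<0$ were left open. We know of no earlier proof of absolutely continuous spectrum for any $c$, and of no rigorous result on the spectral type at $c=0$.

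\begin{theorem}[Spectral type]\label{thm:type}
Let $c>-1$. Almost surely $\sigma(H)=\rr$, and:
\begin{enumerate}
\item If $c<0$, the spectrum is purely absolutely continuous. Every $\mu_x$ has a strictly positive and locally H\"older continuous density.
\item If $c=0$, the spectrum is purely singular continuous.
\item If $c>0$, the spectrum is pure point.
\end{enumerate}
\end{theorem}

The three parts are proved in Sections~\ref{sec:deloc}, \ref{sec:critical} and~\ref{sec:loc}, respectively. The next theorem shows that no energy has to be excluded from the finite-volume statements.

\begin{theorem}[Density of states]\label{thm:dos}
For every $c>-1$, the empirical eigenvalue measure of $H_n$ converges weakly in probability to $\ee\mu_x$. This measure has a strictly positive and locally H\"older continuous density $\rho$.
\end{theorem}

From now on $N=2^n$. An event holds \emph{with overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. Given $O\in C_c^\infty(\rr^k)$ and a symmetric $N\times N$ matrix $A$ with eigenvalues $\lambda_i$, we describe the local statistics by
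\[
\Xi(A;E,\varrho)=\sum_{i_1,\dots,i_k\text{ distinct}}O\big(N\varrho(\lambda_{i_1}-E),\dots,N\varrho(\lambda_{i_k}-E)\big).
\]
Let $\Xi_{\mathrm{GOE}}$ be this quantity for the $N\times N$ GOE with $E=0$ and $\varrho=1/\pi$.

\begin{theorem}[Delocalization and WDM statistics]\label{thm:deloc}
Let $-1<c<0$ and let $I\subset\rr$ be a compact interval.
\begin{enumerate}
\item There is $C<\infty$ such that, with overwhelming probability, every normalized eigenfunction of $H_n$ with eigenvalue in $I$ satisfies $\|\psi\|_\infty^2\le (\log N)^C/N$.
\item For all $k$ and $O$, we have $\ee\,\Xi(H_n;E,\rho(E))-\ee\,\Xi_{\mathrm{GOE}}\to0$ uniformly in $E\in I$.
\end{enumerate}
For $c\le-1$, the same statements hold for $H_n/Z_n$ and $I\subset(-2,2)$, with the semicircle density in place of $\rho$.
\end{theorem}

The proof is in Section~\ref{sec:deloc} and, for $c\le-1$, in Appendix~\ref{sec:meanfield}. On the other side of the transition we consider the eigenfunction correlator of the entire spectrum,
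\[
Q_n(x,y)=\sum_{\lambda\in\sigma(H_n)}|\psi_\lambda(x)\psi_\lambda(y)|.
\]

\begin{theorem}[Localization and Poisson statistics]\label{thm:loc}
Let $c>0$.
\begin{enumerate}
\item For every $\epsilon>0$ there is $C<\infty$ such that, for all $n$ and $x,y\in B_n$,
\[
\ee\, Q_n(x,y)\le C\,2^{-(1+c/2-\epsilon)d(x,y)}.
\]
The same bound holds for $\ee\sup_{t\in\rr}|\langle\delta_y,e^{-itH}\delta_x\rangle|$.
\item For every $E\in\rr$, the points $N(\lambda-E)$, $\lambda\in\sigma(H_n)$, converge in distribution to a Poisson process with intensity $\rho(E)>0$.
\end{enumerate}
\end{theorem}

The exponent $1+c/2$ cannot be improved. Indeed, $|\langle\delta_y,H_n\delta_x\rangle|\le\|H_n\|Q_n(x,y)$, and $\|H_n\|\le Cn$ with overwhelming probability. Hence $\ee\,Q_n(x,y)\ge N^{-1-c/2}/(Cn)$ when $d(x,y)=n$. Summing the first part over $y\notin B_m(x)$ gives the bound $C2^{-(c/2-\epsilon)m}$. This contains~\cite[Thm.~1.2]{SW18} and removes its restrictions on the energy window and on $m$. The second part is~\cite[Thm.~1.1]{SW18} combined with Theorem~\ref{thm:dos}.

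At a Lebesgue-typical energy, $\im G(x;E+i\eta)$ is of order one in the absolutely continuous phase and of order $\eta$ in the localized phase. The critical point lies strictly in between.

\begin{theorem}[Critical scaling]\label{thm:critical}
Let $c=0$ and let $\chi\in C_c^\infty(\rr)$ be a probability density. There are $\epsilon>0$ and $C<\infty$ such that, for $0<\eta\le1$,
\[
C^{-1}\eta^{1-\epsilon}\le\exp\left(\int\chi(E)\,\ee\log\im G(x;E+i\eta)\,dE\right)\le C\eta^{\epsilon}.
\]
\end{theorem}

We do not compute the multifractal exponents or the level statistics at $c=0$, and we have not optimized the power of $\log N$ in Theorem~\ref{thm:deloc}.

The obstacle to reaching $c=0$ from below was identified in~\cite{SWsing,SW19}. One needs a lower bound on the non-averaged density of states at the scale $t_n$. In~\cite{SW19} this bound comes from concentration of measure, which stops at the scale $N^{-1/2}$. In Section~\ref{sec:smooth} we avoid concentration and bound the density of states directly under exponentially tilted measures. The bound is then propagated through the layers by Dyson Brownian motion, following the strategy of~\cite{SW19}. We keep the errors multiplicative and summable, which gives bounded spectral densities, and a strict Schwarz-Pick inequality gives their continuity. The proofs for $c>0$ and $c=0$ use different arguments, described at the beginning of their sections.

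\section{Two-Sided Smoothing by the Potential}\label{sec:smooth}
We write $z=E+i\eta$ and
\[
\rect_a=\{z\in\cp: |E|\le a,\ \eta\le a+10\}.
\]
For a symmetric matrix $A$, let $R(z)=(A-z)^{-1}$ and let $S_A(z)$ be its normalized trace. For a finite set $B$ of indices, let $S^B(z)=|B|^{-1}\tr 1_BR(z)$. We often use the identity $\eta\|R\psi\|^2=\im\langle\psi,R\psi\rangle$, and the Schwarz-Pick inequality $|f'(z)|\le\im f(z)/\eta$ for holomorphic $f:\cp\to\cp$.

Call a finite real symmetric random matrix \emph{admissible} if its entries are independent centered Gaussians (up to symmetry), the diagonal variances lie in $[2,4]$, and
\[
\sup_x\sum_{y\ne x}s_{xy}^p\le C_0\qquad\text{for some } p\in(0,1).
\]
For $c>-1$ we may choose $p\in(1/(2+c),1)$. By~\eqref{eq:variance}, all $H_{n,m}$ are then admissible with the same $p$ and $C_0$, also if the top layer is given a smaller variance. The density of a diagonal entry $V$ is at most $1/\pi$, which gives the spectral averaging bound
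\begin{equation}\label{eq:specavg}
\ee\im(V-\zeta)^{-1}\le1,\qquad\zeta\in\cp.
\end{equation}
By the Schur complement formula, it follows that $\ee\im R_{xx}\le1$. Throughout the paper $K=e^4$.

\begin{theorem}\label{thm:wegner}
For every $a>0$ there is $\kappa\in(0,1]$, depending only on $a$, $p$ and $C_0$, such that every admissible matrix and every set $B$ satisfy
\begin{align}
\pp\big(\im S^B(z)>K+u\big)&\le e^{-u|B|\eta} &&(z\in\cp,\ u\ge0),\label{eq:upper}\\
\pp\big(\im S^B(z)<\kappa\big)&\le e^{-\kappa|B|\eta},\qquad \ee\im S^B(z)\ge\kappa &&(z\in\rect_a).\label{eq:lower}
\end{align}
The same bounds hold for $H$ and every finite $B$.
\end{theorem}

The bound~\eqref{eq:upper} and its proof by exponential moments are essentially~\cite[Thm.~2.2]{SW19}. The new statement is~\eqref{eq:lower}. Lower bounds on the \emph{averaged} density of states of the Anderson model go back to~\cite{Wegner,HM}. Our proof uses the following trace version of the fractional moment bound of~\cite{AM}.

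\begin{lemma}\label{lem:schatten}
Let $A$ be a random real symmetric matrix in which each diagonal entry has conditional density at most $K/\pi$ given the other entries. For every deterministic diagonal matrix $D\ge0$, every $z\in\cp$ and every $p\in(0,1)$,
\[
\ee\tr\big|D^{1/2}R(z)D^{1/2}\big|^p\le\frac{4}{1-p}\sum_y(KD_{yy})^p.
\]
\end{lemma}
\begin{proof}
By continuity we may assume $D>0$. Put $M=D^{1/2}RD^{1/2}$ and $M_u=(M^{-1}-i/u)^{-1}$ for $u>0$. Since $\im M^{-1}\le0$, we have $\im M_u\ge u^{-1}M_u^*M_u$. Let $k(u)$ be the number of singular values of $M$ in $[u,\infty)$. On a subspace of dimension $k(u)$ we have $\|M_u^{-1}\psi\|\le2\|\psi\|/u$. Hence $M_u$ has $k(u)$ singular values in $[u/2,\infty)$, and
\[
k(u)\le4u^{-2}\|M_u\|_\hs^2\le4u^{-1}\sum_y\im(M_u)_{yy}.
\]
By the Schur complement formula, $(M_u)_{yy}=(A_{yy}/D_{yy}-\zeta)^{-1}$, where $\im\zeta\ge1/u$ and $\zeta$ does not involve $A_{yy}$. Therefore $\ee\im(M_u)_{yy}\le\min\{KD_{yy},u\}$. Inserting this into $\tr|M|^p=\int_0^\infty pu^{p-1}k(u)\,du$ proves the lemma.
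\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wegner}]
Fix $z$ and put $F=|B|\eta\im S^B(z)$. For $|\theta|\le1$, let $\pp_\theta$ be the probability measure whose density with respect to $\pp$ is proportional to $e^{\theta F}$. Changing one row and the corresponding column of $A$ changes $R$ by a matrix of rank at most two and norm at most $2/\eta$. It thus changes $F$ by at most $4$. This has the following consequence.
\begin{quote}
$(*)$ Under $\pp_\theta$, the conditional law of any set of entries from one row, given all other entries, has density between $1/K$ and $K$ with respect to its law under $\pp$.
\end{quote}
Fix $x$. Let $A'$ be the minor with $x$ removed, $R'$ its resolvent, and $h$ the off-diagonal part of row $x$. Then
\[
R_{xx}=(A_{xx}-\zeta)^{-1},\qquad\zeta=z+\langle h,R'h\rangle\in\cp.
\]
By $(*)$ and~\eqref{eq:specavg}, $\ee_\theta\im R_{xx}\le K$.

For a lower bound, let $z\in\rect_a$, $D=\operatorname{diag}(s_{xy})_{y\ne x}$ and $M=D^{1/2}R'D^{1/2}$. By $(*)$, Lemma~\ref{lem:schatten} applies to $A'$ under $\pp_\theta$. The trace norm satisfies $\|M\|_1^p\le\tr|M|^p$, so there is $T=T(p,C_0)$ with
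\[
\pp_\theta(\|M\|_1\le T)\ge1/2.
\]
This event depends only on $A'$. Under $\pp$, we have $h=D^{1/2}g$ with a standard Gaussian vector $g$ independent of $A'$, and the singular value decomposition gives $\ee_g|\langle g,Mg\rangle|\le\|M\|_1$. So if $\|M\|_1\le T$, then $|\zeta|\le L:=2a+10+2T$ with conditional $\pp$-probability at least $1/2$.

The function $v\mapsto\im(v-\zeta)^{-1}$ has integral $\pi/2$ over $|v-\re\zeta|\le\im\zeta$. For $|\zeta|\le L$, its average over $v=A_{xx}$ is therefore at least $\pi\varrho_0/2$, where $\varrho_0>0$ is a lower bound on $[-2L,2L]$ for the centered Gaussian densities with variance in $[2,4]$. Applying $(*)$ to the whole row,
\[
\ee_\theta\im R_{xx}\ge K^{-1}\,\ee_\theta\big[\ee[\im R_{xx}\mid A']\big]\ge\frac{\pi\varrho_0}{8K}=:2\kappa .
\]

We have shown that $\frac{d}{d\theta}\log\ee e^{\theta F}=\ee_\theta F$ is at most $K|B|\eta$, and at least $2\kappa|B|\eta$ if $z\in\rect_a$. Integrating from $0$ to $\pm1$ gives $\ee e^F\le e^{K|B|\eta}$ and $\ee e^{-F}\le e^{-2\kappa|B|\eta}$. Markov's inequality yields the two tail bounds, and $\theta=0$ yields the bound on the mean. All three pass to $H$ by strong resolvent convergence.
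\end{proof}

Since $|S_A'|\le\eta^{-2}$, a union bound over a grid gives the following uniform version, with a smaller $\kappa$.

\begin{corollary}\label{cor:uniform}
For every $a>0$ there are $\kappa\in(0,1]$ and $C<\infty$ with the following property. If $A$ is admissible of size $N$ and $\eta_*\ge1/N$, then with probability at least $1-CN^4e^{-\kappa N\eta_*}$,
\[
\kappa\le\im S_A(z)\le2K\qquad\text{for all } z\in\rect_a \text{ with } \eta\ge\eta_*.
\]
\end{corollary}

We will twice need that two-sided bounds force a measure to have mass at distance $O(\eta)$ from $E$. Write $P_z(\lambda)=\im(\lambda-z)^{-1}$.

\begin{lemma}\label{lem:square}
Let $\Lambda=8K/\kappa$ and $b=\kappa/(2+2\Lambda^2)$. If a measure $\nu$ satisfies $\int P_z\,d\nu\ge\kappa$ and $\int P_{E+i\Lambda\eta}\,d\nu\le2K$, then $\int P_z^2\,d\nu\ge b/\eta$.
\end{lemma}
\begin{proof}
Considering $|\lambda-E|\le\Lambda\eta$ and $|\lambda-E|>\Lambda\eta$ separately, we find
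\[
P_z\le(1+\Lambda^2)\,\eta P_z^2+2\Lambda^{-1}P_{E+i\Lambda\eta}.
\]
Now integrate against $\nu$.
\end{proof}

We close with the parts of Theorems~\ref{thm:type} and~\ref{thm:dos} that do not distinguish the phases. If $(E-\delta,E+\delta)$ misses $\sigma(H)$, then $\im S^B(z)\le\eta/\delta^2$ for all $B$. Taking $\eta$ small and $|B|\to\infty$ in~\eqref{eq:lower} shows that this has probability zero. Hence $\sigma(H)=\rr$ almost surely.

Next, let $G_k(x;z)$ be the diagonal Green function of $\sum_{r\le k}\sqrt{t_r}\Phi_r$, so that $G_\infty=G$, and let $\mm(z)=\ee\, G(x;z)$. Since $\ee\|\Phi_r\psi\|^2\le2\|\psi\|^2$, the resolvent identity gives
\[
\ee|G_n(x;z)-G_k(x;z)|\le C\sqrt{t_k}\,\eta^{-2}\qquad (k\le n\le\infty).
\]
The law of large numbers for the independent blocks of level $k$, followed by $k\to\infty$, yields
\begin{equation}\label{eq:global}
\lim_{n\to\infty}\ee|S_{H_n}(z)-\mm(z)|=0\qquad(z\in\cp).
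\end{equation}
This is the convergence asserted in Theorem~\ref{thm:dos}. By~\eqref{eq:specavg} and~\eqref{eq:lower}, $\kappa\le\im\mm\le1$ on $\rect_a$. Thus $\rho$ exists and is locally bounded below, and only its H\"older continuity remains to be proved.

\section{Subordination under Dyson Brownian Motion}\label{sec:dbm}
Let $A$ be a deterministic real symmetric $N\times N$ matrix with empirical eigenvalue measure $\nu$. Let $\Phi(s)$ be the symmetric matrix Brownian motion with entry variances $(1+\delta_{xy})s/N$. In this section $R_s$, $G_s(x;\cdot)$ and $S_s$ denote the resolvent of $A+\Phi(s)$, its diagonal entries and its normalized trace. By It\^o's formula~\cite[Thm.~4.1]{SW18},
\begin{equation}\label{eq:flow}
dR_s=\big(S_sR_s^2+N^{-1}R_s^3\big)\,ds-R_s\,d\Phi(s)\,R_s.
\end{equation}
Let $t\in(0,1]$. For each $z\in\cp$ there is a unique $w=w(z)\in\cp$ with $z=w-tS_0(w)$, and $w(z)$ is holomorphic~\cite{Biane}. Taking imaginary parts and using the Cauchy-Schwarz inequality, we get
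\begin{equation}\label{eq:sub}
t\int\frac{d\nu(\lambda)}{|\lambda-w|^2}=1-\frac{\im z}{\im w}<1,\qquad|w-z|\le\sqrt t.
\end{equation}
The integral decreases as $\im w$ increases. Consequently,
\begin{equation}\label{eq:lift}
\im S_0(\re w+i\kappa t)\ge\kappa\quad\Longrightarrow\quad\im w\ge\kappa t.
\end{equation}
The following estimate is a variant of the method of characteristics of~\cite{HL,SWrp}. What matters for us is that the error is small relative to $\im G_0$.

\begin{proposition}\label{prop:step}
Given $a>0$ and $\kappa\in(0,1]$, there is $C<\infty$ with the following property. Suppose that $\im S_0(w)\ge\kappa$ for all $w\in\rect_{a+\sqrt t}$ with $\im w\ge\kappa t$. Then $\im w(z)\ge\kappa t$ for all $z\in\rect_a$. Moreover, if $\ell\ge n=\log_2N\ge1$ and $N\eta_*\ge C\ell^2$, then with probability at least $1-CN^6e^{-\ell^2/C}$,
\[
|G_t(x;z)-G_0(x;w(z))|\le\frac{C\ell}{\sqrt{N\eta_*}}\,\im G_0(x;w(z))
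\]
for all $x$ and all $z\in\rect_a$ with $\im z\ge\eta_*$.
\end{proposition}
\begin{proof}
The first claim follows from~\eqref{eq:sub} and~\eqref{eq:lift}. For the second, fix $x$ and $z=E+i\eta$. Put $w=w(z)$, $h=\im S_0(w)\ge\kappa$ and $g=\im G_0(x;w)$. The deterministic line $z_s=w-sS_0(w)$ ends at $z_t=z$. Its height $\eta_s=\im z_s$ satisfies
\[
\int_0^s\frac{h\,du}{\eta_u^{k+1}}\le\frac1{k\eta_s^k}\quad(k\ge1),\qquad\int_u^s\frac{h\,dv}{\eta_v}=\log\frac{\eta_u}{\eta_s}\le\log(1+N).
\]
Define $X_s=S_s(z_s)-S_0(w)$ and $Y_s=G_s(x;z_s)-G_0(x;w)$. With $R=R_s(z_s)$, equation~\eqref{eq:flow} gives
\begin{align*}
dX_s&=\big(X_sN^{-1}\tr R^2+N^{-2}\tr R^3\big)\,ds+dM_s, & d\langle M\rangle_s&=2N^{-3}\tr|R|^4\,ds,\\
dY_s&=\big(X_s(R^2)_{xx}+N^{-1}(R^3)_{xx}\big)\,ds+d\tilde M_s, & d\langle\tilde M\rangle_s&=2N^{-1}\|R\delta_x\|^4\,ds.
\end{align*}
Here the bracket is the sum of the quadratic variations of the real and imaginary parts.

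Let $\tau$ be the first time at which $|X_s|=h\eta/\eta_s$ or $|Y_s|=g$, and let $\tau=t$ if there is none. Up to time $\tau$ we have $\im S_s(z_s)\le h(1+\eta/\eta_s)\le2h$ and $\im G_s(x;z_s)\le2g$. Hence
\[
\langle M\rangle_{s\wedge\tau}\le\frac{2}{(N\eta_s)^2},\qquad\langle\tilde M\rangle_\tau\le\frac{8g^2}{hN\eta}.
\]
We apply the exponential maximal inequality for martingales at the $O(n)$ times at which $\eta_s$ halves. Outside an event of probability $Cne^{-\ell^2/C}$, this gives
\[
|M_s|\le\frac{\ell}{N\eta_s},\qquad|\tilde M_s|\le\frac{\ell g}{\sqrt{hN\eta}}\qquad(s\le\tau).
\]
Using $|(R^k)_{yy}|\le\im R_{yy}/\eta_s^{k-1}$ for $k\ge2$, we then obtain
\[
|X_s|\le\frac{3\ell}{N\eta_s}+\int_0^sb_u|X_u|\,du,\qquad b_u=\frac h{\eta_u}\Big(1+\frac\eta{\eta_u}\Big).
\]
Since $\exp\int_u^sb_v\,dv\le e\,\eta_u/\eta_s$, Gr\"onwall's inequality yields
\[
|X_s|\le\frac{3\ell}{N\eta_s}\Big(1+2e\int_0^s\frac{h\,du}{\eta_u}\Big)\le\frac{C\ell n}{N\eta_s}.
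\]
Inserting this into the equation for $Y$ gives
\[
|Y_s|\le\frac{Cg\ell n}{hN\eta}+\frac{\ell g}{\sqrt{hN\eta}}\le\frac{C\ell g}{\sqrt{N\eta}}.
\]
If $N\eta_*/\ell^2$ is large enough, both bounds stay strictly below the stopping thresholds. Thus $\tau=t$, which proves the estimate for fixed $x$ and $z$.

Finally, take a union bound over $x$ and over a grid of mesh $N^{-2}$. Both $G_t(x;\cdot)$ and $G_0(x;w(\cdot))$ map $\cp$ holomorphically to itself. By the Schwarz-Pick inequality, passing to the nearest grid point changes each of them by at most $C/N$ times its imaginary part.
\end{proof}

The flow also gives the regularity of $\rho$ when the layers are weak.

\begin{proof}[Proof of Theorem~\ref{thm:dos} for $c\ge0$]
Let $A$ be admissible of size $N$ and let $1/N\le\eta\le1$. By~\eqref{eq:upper}, the $L^2(\pp)$-norm of $\im S_A(z)$ is bounded by a constant. Integrating $|S_A'|\le\im S_A/\eta$ downward from $E+i$ shows that the norm of $S_A(z)$ is at most $C\log(2/\eta)$.

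Put $\mm_n=\ee S_{H_n}$. Since $H_k$ has the law of $H_{k,k-1}+\Phi(t_k)$ and $t_k\le1/N_k$, the expected trace of~\eqref{eq:flow} gives
\[
|\mm_k(z)-\mm_{k-1}(z)|\le\frac{C\log(2/\eta)}{N_k\eta}\qquad(1/N_k\le\eta\le1).
\]
On the other hand, $\partial_zS_{H_n}$ is minus the sum of the derivatives of $S_{H_n}$ with respect to the diagonal entries. Gaussian integration by parts in these entries yields
\[
|\mm_n'(z)|\le\big|\ee[S_{H_n}(z)\tr H_n]\big|\le C\sqrt N\log(2/\eta).
\]
Given $\eta\le1/4$, choose $n$ with $\eta^{-3/2}\le N<2\eta^{-3/2}$. We sum the first estimate over $k>n$ and apply Cauchy's inequality on the disc of radius $\eta/2$ about $z$. Together with the second estimate, this gives $|\mm'(z)|\le C\eta^{-3/4}\log(2/\eta)$. Hence $\mm$ is H\"older continuous up to the real axis.
\end{proof}

\section{Proof of Delocalization}\label{sec:deloc}
In this section $\gamma=-c\in(0,1)$, so that $N_kt_k=N_k^\gamma$. We set $\eta_k=N_k^{-1+\gamma/2}$. All results for this phase come from the following bounds, which are uniform in the volume.

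\begin{theorem}\label{thm:green}
For every $a>0$ there are $\beta\in(0,1)$, $C<\infty$ and random variables $Y_x$ with $\pp(Y_x>u)\le Ce^{-u^\beta}$ such that
\[
|G_n(x;z)|\le Y_x,\qquad|\partial_zG_n(x;z)|\le Y_x\,\eta^{\beta-1}
\]
for all $n$ and all $z\in\rect_a$ with $\eta\ge2\eta_n$. Moreover, $\inf_{z\in\rect_a}\im G(x;z)>0$ almost surely.
\end{theorem}
\begin{proof}
Fix $x$ and drop it from the notation. Let $a'=a+1+\sum_k\sqrt{t_k}$, and take $\kappa$ from Corollary~\ref{cor:uniform} for $\rect_{a'+1}$. Let $A_k$ be the restriction of $\sum_{r<k}\sqrt{t_r}\Phi_r$ to $B_k(x)$, and let $w_k$ be its subordination function at time $t_k$. Fix $k_*\ge1$ such that $\kappa t_k\ge2\eta_{k-1}$ and $N_k^{-\gamma/8}\le1/2$ for $k\ge k_*$. Let $\mathcal G_k$ be the event that
\begin{align}
&\kappa\le\im S_{A_k}(w)\le2K &&(w\in\rect_{a'+1},\ \im w\ge\eta_k),\label{eq:good1}\\
&|G_k(z)-G_{k-1}(w_k(z))|\le N_k^{-\gamma/8}\im G_{k-1}(w_k(z)) &&(z\in\rect_{a'},\ \im z\ge\eta_k).\label{eq:good2}
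\end{align}
Corollary~\ref{cor:uniform} and Proposition~\ref{prop:step}, applied conditionally on $A_k$ with $\ell=N_k^{\gamma/10}$, give $\pp(\mathcal G_k^c)\le C\exp(-N_k^{\gamma/6})$. Let $k_0$ be the least $k\ge k_*$ such that $\mathcal G_j$ holds for all $j>k$. Then $\pp(k_0>k)\le C\exp(-N_k^{\gamma/6})$. We will prove the theorem with $Y_x=CN_{k_0}^4$, which has the stated tail if $\beta<\gamma/24$.

\emph{Step 1: Descent through the layers.} Let $n>k\ge k_0$ and let $z\in\rect_{a+1}$ with $\eta\ge\eta_n$. Define $z_n=z$ and $z_{j-1}=w_j(z_j)$ for $k<j\le n$. By~\eqref{eq:sub}, all these points lie in $\rect_{a'}$. We have $\im z_{j-1}=\im z_j+t_j\im S_{A_j}(z_{j-1})$. So~\eqref{eq:lift} and~\eqref{eq:good1} give
\begin{equation}\label{eq:heights}
\eta_{j-1}\le\kappa t_j\le\im z_{j-1}\le\eta+Ct_j.
\end{equation}
Thus~\eqref{eq:good2} applies at every step. Its relative errors are summable, and we obtain
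\begin{equation}\label{eq:descent}
C^{-1}\le\frac{\im G_n(z)}{\im G_k(z_k)}\le C,\qquad|G_n(z)-G_k(z_k)|\le CN_k^{-\gamma/8}\im G_k(z_k).
\end{equation}
Take $k=k_0$. Then $|G_n(z)|\le C/\im z_{k_0}\le CN_{k_0}$. For $n\le k_0$ this follows directly from $|G_n(z)|\le1/\eta_n$. Furthermore, $z_{k_0}$ lies in a compact subset of $\cp$ that depends on neither $n$ nor $z$. Hence $\im G_n(z)$ has a positive random lower bound, which survives the limit $n\to\infty$.

\emph{Step 2: Contraction.} Hyperbolic contraction is a familiar tool for the Anderson model on trees~\cite{FHS}. Here it comes from the two-sided bound~\eqref{eq:good1}. Let $w=z_{j-1}$, $v=\im w$ and $y=\im z_j$, and let $\nu$ be the eigenvalue measure of $A_j$. From $\re(\lambda-w)^{-2}=|\lambda-w|^{-2}-2P_w(\lambda)^2$ and~\eqref{eq:sub} we get
\[
\frac1{|w_j'(z_j)|}\ge\re\big(1-t_jS_{A_j}'(w)\big)=\frac yv+2t_j\int P_w^2\,d\nu\ge\frac{y+2bt_j}{v}.
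\]
The last step is Lemma~\ref{lem:square}. Its upper hypothesis follows from~\eqref{eq:good1} if $\Lambda v\le1$ and is trivial otherwise. Therefore
\begin{equation}\label{eq:contract}
|w_j'(z_j)|\,\frac{\im z_j}{\im z_{j-1}}\le\frac{\im z_j}{\im z_j+2bt_j}.
\end{equation}
The right side is always at most $1$. By~\eqref{eq:heights}, it is at most a constant $q<1$ whenever $t_j\ge\eta$.

\emph{Step 3: The derivative.} The bound is trivial for $\eta\ge1$, so let $z\in\rect_a$ with $2\eta_n\le\eta\le1$. Let $J$ be the largest integer in $[0,n]$ with $t_J\ge\eta$, and put $k=\lfloor J/2\rfloor$. Then $\eta\ge1/N_{J+1}$. If $k<k_0$, we simply have $|G_n'(z)|\le\eta^{-2}\le N_{k_0}^4$.

If $k\ge k_0$, consider the holomorphic function $g(z)=G_k(z_k)$. By Step~1, $\im g\le CN_{k_0}$ on the disc of radius $\eta/2$ about $z$. The chain rule, the Schwarz-Pick inequality for $G_k$, and~\eqref{eq:contract} give
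\[
\eta|g'(z)|\le q^{J-k}\im g(z).
\]
Cauchy's inequality and~\eqref{eq:descent} give $\eta|G_n'(z)-g'(z)|\le CN_k^{-\gamma/8}N_{k_0}$. Since $\eta\ge2^{-J-1}$, we have $q^{J-k}+N_k^{-\gamma/8}\le C\eta^\beta$ for small $\beta>0$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:type} and~\ref{thm:dos} for $c<0$]
The derivative bound makes $G_n(x;\cdot)$ H\"older continuous with exponent $\beta$ and constant $CY_x$ on $\rect_a\cap\{\eta\ge2\eta_n\}$. To see this, join two points $z,z'$ by a path that first rises by $|z-z'|$. Letting $n\to\infty$, we find that $G(x;\cdot)$ is almost surely bounded and H\"older continuous on $\rect_a$, with imaginary part bounded below. This holds for all $x$ and all integers $a$ at once, which proves the first part of Theorem~\ref{thm:type}. Since $\ee Y_x<\infty$, the function $\mm$ is also H\"older continuous on $\rect_a$.
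\end{proof}

For the local statistics we use the theorem of Landon, Sosoe and Yau. Fix $\delta,\kappa>0$. Call a matrix $A$ \emph{regular at $E$} if $\|A\|\le N$ and
\[
\kappa\le\im S_A(z)\le1/\kappa\qquad\text{for }|\re z-E|\le N^{-\delta},\quad N^{-1+\delta}\le\im z\le10.
\]

\begin{proposition}[{\cite[Thm.~2.2]{LSY}}]\label{prop:lsy}
Let $N^{-1+2\delta}\le t\le N^{-3\delta}$ and
\[
\rho_A=\pi^{-1}\lim_{\eta\downarrow0}\im S_A(w(E+i\eta)).
\]
Then $\ee\,\Xi(A+\Phi(t);E,\rho_A)-\ee\,\Xi_{\mathrm{GOE}}\to0$, uniformly over deterministic $A$ that are regular at $E$.
\end{proposition}

\begin{corollary}\label{cor:lsy}
Let $t$ be as above. Suppose that $A$ is random, independent of $\Phi(t)$, and regular at $E=E_n$ with overwhelming probability. Suppose also that $\rho_A\to\varrho$ in probability and that $\varrho_n\to\varrho>0$. Then $\ee\,\Xi(A+\Phi(t);E_n,\varrho_n)-\ee\,\Xi_{\mathrm{GOE}}\to0$.
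\end{corollary}
\begin{proof}
The irregular $A$ contribute $o(1)$ because $|\Xi|\le CN^k$. For regular $A$, \eqref{eq:sub} and~\eqref{eq:lift} give $\kappa\le\pi\rho_A\le1/\kappa$. For $\theta$ in a compact subset of $(0,\infty)$, we have $|O(\theta\alpha)-O(\alpha)|\le|\theta-1|\,\tilde O(\alpha)$ with a fixed nonnegative $\tilde O\in C_c^\infty$. Apply Proposition~\ref{prop:lsy} to both $O$ and $\tilde O$. Conditionally on $A$, the difference in question is then $o(1)+O(|\varrho_n/\rho_A-1|)$, and bounded convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deloc} for $-1<c<0$]
Let $I\subset[-a,a]$ and take $Y_x$ from Theorem~\ref{thm:green} for $\rect_{a+1}$. With overwhelming probability, $\max_{x\in B_n}Y_x\le n^{2/\beta}$. By Corollary~\ref{cor:uniform}, the matrix $A=H_{n,n-1}$ satisfies the hypothesis of Proposition~\ref{prop:step} with $t=t_n$, also with overwhelming probability. Choose $\ell=n$ and $\eta_*=n^3/N$. For an eigenvalue $\lambda\in I$ and $w=w(\lambda+i\eta_*)$, we have $\im w\ge\kappa t_n\ge2\eta_{n-1}$. Hence
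\[
|\psi_\lambda(x)|^2\le\eta_*\im G_n(x;\lambda+i\eta_*)\le2\eta_*\im G_{n-1}(x;w)\le2n^{3+2/\beta}/N.
\]

For the second part it suffices to consider a sequence $E_n\to E$ in $I$. With overwhelming probability every GOE block has norm at most $n$, so $\|A\|\le Cn$. By Corollary~\ref{cor:uniform}, $A$ is then regular at $E_n$ with overwhelming probability, and $t_n$ lies in the allowed range if $\delta$ is small.

It remains to identify $\rho_A$. For regular $A$ and small $\eta$, the point $w=w(E_n+i\eta)$ satisfies $|w-E_n|\le2\sqrt{t_n}$ and $\im w\ge2\eta_{n-1}$. For fixed $\epsilon>0$ and large $n$, Theorem~\ref{thm:green} therefore gives
\[
|S_A(w)-S_A(E+i\epsilon)|\le C\epsilon^\beta\,\frac1N\sum_{x\in B_n}Y_x.
\]
The right side has mean $O(\epsilon^\beta)$, and $S_A(E+i\epsilon)\to\mm(E+i\epsilon)$ in probability by~\eqref{eq:global}. Letting $\epsilon\to0$ shows that $\rho_A\to\rho(E)$ in probability. Now apply Corollary~\ref{cor:lsy} with $\varrho_n=\rho(E_n)$.
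\end{proof}

\section{Proof of Localization}\label{sec:loc}
Let $c>0$. We compare the eigenbases at different levels directly and keep track of their $\ell^1$-norms. For $m<n$, let $(E_i,\psi_i)$ be the eigenpairs of $H_n$ and $(\lambda_j,\phi_j)$ those of $H_{n,m}$. The spectra are almost surely simple, the eigenfunctions are taken real and normalized, and each $\phi_j$ is supported in one block of level $m$. Put $U_{ij}=\langle\psi_i,\phi_j\rangle$.

\begin{lemma}\label{lem:overlap}
Let $m<n\le(1+c/4)m$ and $\theta=nN_m^{-1-c/2}$. With overwhelming probability, for all $i$ and $j$,
\[
\sum_l|U_{il}|\le2n,\qquad\sum_l|U_{lj}|\le2n,\qquad|U_{ij}|\le\frac{2n\theta}{|E_i-\lambda_j|}.
\]
\end{lemma}
\begin{proof}
Let $W=H_n-H_{n,m}$. Given $H_{n,m}$, each $\langle\phi_l,W\phi_j\rangle$ is a centered Gaussian with variance at most $2\sum_{r>m}t_r/N_r\le N_m^{-2-c}$. With overwhelming probability, all of them are bounded by $\theta$.

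Also with overwhelming probability, both matrices have norm at most $Cn$, and neither has more than $n^2$ eigenvalues in any interval of length $2/N$. The latter follows from~\eqref{eq:upper} with $\eta=2/N$ and a union bound, since $[E-\eta,E+\eta]$ contains at most $2N\eta\im S_A(E+i\eta)$ eigenvalues of $A$. On this event, for every real $E$ and large $n$,
\begin{equation}\label{eq:far}
\sum_{j:\,|\lambda_j-E|>1/N}\frac\theta{|\lambda_j-E|}\le C\theta Nn^3\le Cn^4N_m^{-c/4}\le\frac12,
\end{equation}
and the same holds for the $E_i$.

Put $u_i=\sum_l|U_{il}|$. The identity $(E_i-\lambda_j)U_{ij}=\sum_lU_{il}\langle\phi_l,W\phi_j\rangle$ gives $|U_{ij}|\le\theta u_i/|E_i-\lambda_j|$. By the Cauchy-Schwarz inequality, the indices with $|E_i-\lambda_j|\le1/N$ contribute at most $n$ to $u_i$. By~\eqref{eq:far}, the others contribute at most $u_i/2$. Thus $u_i\le2n$, which proves the first and third bounds. Splitting a column sum in the same way and using the third bound proves the second.
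\end{proof}

\begin{lemma}\label{lem:lone}
For every $\epsilon\in(0,1)$, all eigenfunctions of $H_n$ satisfy $\|\psi\|_1\le N^\epsilon$ with overwhelming probability.
\end{lemma}
\begin{proof}
Set $n_0=n$ and $n_{i+1}=\lceil n_i/(1+c/4)\rceil$, and stop at the first $n_J\le\epsilon n$. For large $n$, the number $J$ is bounded and every $n_i$ is at least a fixed multiple of $n$. So with overwhelming probability, Lemma~\ref{lem:overlap} holds for the pairs $(n_i,n_{i+1})$ in all blocks at once. Each step multiplies the largest $\ell^1$-norm by at most $2n$. At level $n_J$ the norms are at most $N^{\epsilon/2}$. Hence $\|\psi\|_1\le(2n)^JN^{\epsilon/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc} and of Theorem~\ref{thm:type} for $c>0$]
Extend $Q_k$ to all of $\nn$ as the correlator of the block of level $k$ if $d(x,y)\le k$, and as zero otherwise. By symmetry,
\[
\Delta_n=\ee\sum_y\big(Q_n(x,y)-Q_{n-1}(x,y)\big)_+
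\]
does not depend on $x$. Take $m=n-1$ with $n$ large, and put $T_{jl}=\sum_i|U_{ij}U_{il}|\le1$. Expanding $\psi_i$ in the $\phi_j$ and using $T_{jj}=1$, we get
\[
Q_n(x,y)\le Q_{n-1}(x,y)+\sum_{j\ne l}T_{jl}|\phi_j(x)\phi_l(y)|.
\]
Every $E_i$ is at distance at least $|\lambda_j-\lambda_l|/2$ from one of $\lambda_j$ and $\lambda_l$. On the event of Lemma~\ref{lem:overlap}, this gives $T_{jl}\le\omega/|\lambda_j-\lambda_l|$ with $\omega=16n^2\theta$. We now average over $x\in B_n$, use Lemma~\ref{lem:lone} for the $\phi_j$, and use $Q_n\le1$ on the exceptional event. The result is
\[
\Delta_n\le N^{2\epsilon-1}\,\ee\sum_{\substack{j\ne l\\|\lambda_j|,|\lambda_l|\le Cn}}\min\Big\{1,\frac{\omega}{|\lambda_j-\lambda_l|}\Big\}+O(N^{-D}).
\]

Minami's estimate~\cite{Minami,CGK} says that the expected number of pairs $j\ne l$ with both eigenvalues in an interval of length $u$ is at most $CN^2u^2$. It applies because the diagonal entries are independent of the others and of each other, with a common bounded density. Covering $[-Cn,Cn]$ by intervals, we see that the expected number of pairs in our sum with $|\lambda_j-\lambda_l|\le u$ is at most $N^2\min\{1,Cnu\}$. The expected sum is therefore at most
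\[
\int_0^1N^2\min\{1,Cn\omega/v\}\,dv\le Cn^2N^2\omega .
\]
Since $\omega\le Cn^3N^{-1-c/2}$, we conclude that $\Delta_n\le CN^{-c/2+3\epsilon}$. After increasing $C$, this holds for all $n\ge1$.

Let $d=d(x,y)\ge1$ and $3\epsilon<c/2$. There are $N_{d-1}$ equivalent sites at distance $d$ from $x$, and $Q_{d-1}$ vanishes on them. Telescoping gives
\[
N_{d-1}\,\ee\, Q_n(x,y)\le\sum_{k\ge d}\Delta_k\le CN_d^{-c/2+3\epsilon},
\]
which is the claimed decay. By strong resolvent convergence,
\[
\sup_t|\langle\delta_y,e^{-itH}\delta_x\rangle|\le\liminf_{n\to\infty}Q_n(x,y),
\]
so Fatou's lemma gives the dynamical bound. That bound is summable in $y$. The orbit $\{e^{-itH}\delta_x\}$ is thus almost surely relatively compact, and the RAGE theorem~\cite{AW} places $\delta_x$ in the pure point subspace.

Finally,~\cite[Thm.~1.1]{SW18} proves convergence to the Poisson process of intensity $\rho(E)$ at every Lebesgue point $E$ of $\rho$. By Theorem~\ref{thm:dos}, every real $E$ is such a point.
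\end{proof}

\section{The Critical Point}\label{sec:critical}
Let $c=0$ and write $G(z)=G(1;z)$. Our object of study is the hyperbolic derivative
\[
F(z)=\frac{\eta\,G'(z)}{\im G(z)}=v^Tv,\qquad v=\frac\phi{\|\phi\|},\qquad\phi=R(z)\delta_1,
\]
which satisfies $|F|\le1$. Absolutely continuous spectrum forces $F\to0$ as $\eta\downarrow0$, while point spectrum forces $|F|\to1$. We show that the layer with $N_r\approx1/\eta$ is strong enough to prevent both.

\begin{theorem}\label{thm:hyp}
For all $a>0$ and $p\in(0,1]$ there is $\epsilon>0$ with the following property. For every event $\mathcal A$ with $\pp(\mathcal A)\ge p$, there is $\eta_0>0$ such that
\[
\ee\big[1_{\mathcal A}|F(z)|^2\big]\ge\epsilon,\qquad\ee\big[1_{\mathcal A}(1-|F(z)|^2)\big]\ge\epsilon
\]
for all $|E|\le a$ and $0<\eta\le\eta_0$.
\end{theorem}

The first step is to confine $v$ to a block.

\begin{lemma}\label{lem:confine}
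Let $B=B_r$ and $N=N_r$. If $N\eta\ge1$, then $\ee\|1_{B^c}v\|^2\le4/(N\eta)$.
\end{lemma}
\begin{proof}
By strong resolvent convergence we may work in a finite volume. Testing $(H-z)\phi=\delta_1$ against $1_{B^c}\phi$ gives
\[
\eta\|1_{B^c}v\|^2=\im\sum_{x\notin B}\sum_{y\in B}H_{xy}\,\overline{v(x)}v(y).
\]
In this sum the variance $s_{xy}=s_x$ depends only on $x$. By~\eqref{eq:variance}, $\sum_xs_x\le1/N$ and $s_x\le1/(2N^2)$. With $\xi=R\bar v$, the derivative of $\overline{v(x)}v(y)$ with respect to $H_{xy}$ is
\[
-\overline{R_{xx}}\,|v(y)|^2-R_{yy}|v(x)|^2+2\,\overline{v(x)}v(y)\re\big[\xi(x)v(y)+\xi(y)v(x)-R_{xy}\big].
\]
We integrate by parts and take imaginary parts. The first term contributes at most $\sum_xs_x\,\ee\im R_{xx}\le1/N$. The contribution of the second term is nonpositive. Since $\|\xi\|$ and $\|R\|$ are at most $1/\eta$, the third contributes at most $6\max_xs_x/\eta\le3/(N^2\eta)$.
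\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Since $\epsilon$ may depend only on $a$ and $p$, an approximation argument lets us assume that $\mathcal A$ depends on finitely many layers. Let $u\ge1$ be a large constant. Given a small $\eta$, choose $B=B_r$ and $N=N_r$ with $u\le N\eta<2u$. For small $\eta_0$, the event $\mathcal A$ does not involve layer $r$.

Take $\kappa$ from Theorem~\ref{thm:wegner}, and $\Lambda,b$ from Lemma~\ref{lem:square}. Let $\mathcal E$ be the event that
\[
\|1_{B^c}v\|\le\tfrac1{10},\qquad\kappa\le\im S^B(z)\le2K,\qquad\im S^B(E+i\Lambda\eta)\le2K.
\]
Then $\pp(\mathcal E^c)\le400/u+3e^{-\kappa u}$. We fix $u\ge2/b$ so that this is at most $p/4$. On $\mathcal E$, Lemma~\ref{lem:square} gives
\begin{equation}\label{eq:hslower}
\|(\im R)1_B\|_\hs^2\ge bN/\eta.
\end{equation}

\emph{Step 1: A small function has a small gradient.} The block of $\sqrt{t_r}\Phi_r$ on $B$ is $\sigma\sum_\alpha g_\alpha X_\alpha$. Here $\sigma^2=2/N^2$, the $g_\alpha$ are independent standard Gaussians, and the $X_\alpha$ form a Hilbert-Schmidt orthonormal basis of the real symmetric matrices on $B$. Let $\nabla$ denote differentiation in the $g_\alpha$, so that $\partial_\alpha\phi=-\sigma RX_\alpha\phi$. For any operator $M$ and vector $\psi$,
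\begin{equation}\label{eq:basis}
\sum_\alpha\|MX_\alpha\psi\|^2=\tfrac12\|M1_B\|_\hs^2\|1_B\psi\|^2+\tfrac12\|M1_B\bar\psi\|^2,
\end{equation}
and the second term is at most the first. Consider the two functions
\[
f_1(\phi)=\frac{\phi^T\phi}{\|\phi\|^2}=F,\qquad f_2(\phi)=\frac{\phi\phi^*-\bar\phi\phi^T}{2i\|\phi\|^2}.
\]
The second takes values in the Hilbert-Schmidt operators and has $\|f_2\|^2=(1-|F|^2)/2$. Both satisfy $\|Df(\phi)\|\le C/\|\phi\|$ and $\|D^2f(\phi)\|\le C/\|\phi\|^2$. By the chain rule and~\eqref{eq:basis}, the Hilbert-Schmidt norm of the Hessian obeys
\[
\|\nabla^2f\|\le C\sigma^2\|R1_B\|_\hs^2=\frac{2C\im S^B(z)}{N\eta}.
\]
Hence $\ee\|\nabla^2f\|^2\le C$ by~\eqref{eq:upper}.

Now expand $f$ in Hermite polynomials of the $g_\alpha$, with all other variables fixed. In the second moments of $f$, $\nabla f$ and $\nabla^2f$, the component of degree $k$ has the weights $1$, $k$ and $k(k-1)$. Since $k\le j+k(k-1)/j$ for every integer $j\ge1$, we obtain
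\begin{equation}\label{eq:hermite}
\ee\big[1_{\mathcal A}\|\nabla f\|^2\big]\le j\,\ee\big[1_{\mathcal A}\|f\|^2\big]+C/j.
\end{equation}

\emph{Step 2: The gradient is large where the function is small.} We claim that for $f=f_1$ and $f=f_2$,
\begin{equation}\label{eq:gradient}
\|\nabla f\|\ge\frac1{5u}-C\|f\|\qquad\text{on }\mathcal E\cap\{\|f\|\le\tfrac1{10}\}.
\end{equation}
By homogeneity, $\partial_\alpha f=Df(v)[\xi_\alpha]$ with $\xi_\alpha=-\sigma RX_\alpha v$. On $\mathcal E$ we have $\sum_\alpha\|\xi_\alpha\|^2\le\sigma^2\|R1_B\|_\hs^2\le4K$.

For $f_1$, we have $Df_1(v)[\xi]=2v^T\xi-2F\re\langle v,\xi\rangle$. By~\eqref{eq:basis},
\[
\Big(\sum_\alpha|v^T\xi_\alpha|^2\Big)^{1/2}\ge N^{-1}\|1_BRv\|\,\|1_Bv\|.
\]
The spectral theorem gives $\eta\im\langle v,Rv\rangle=(1-\re F)/2$. Therefore
\[
\eta\|1_BRv\|\ge\eta|\langle1_Bv,Rv\rangle|\ge\frac{1-\re F}2-\frac1{10}\ge\frac14,
\]
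and~\eqref{eq:gradient} follows.

The function $f_2$ is invariant under multiplication of $\phi$ by a phase. We may thus rotate $v$, and with it the $\xi_\alpha$, so that $v^Tv\ge0$. Then $\|\im v\|^2=(1-|F|)/2\le\|f_2\|^2$, so $v$ is within $2\|f_2\|$ of a real unit vector $v_0$. In particular $\|1_Bv_0\|^2\ge1/2$. Replacing $v$ by $v_0$ in $Df_2(v)[-\sigma RX_\alpha v]$ changes the norm of the gradient by at most $C\|f_2\|$. At the real vector $v_0$,
\[
Df_2(v_0)[\xi]=(\im\xi)v_0^T-v_0(\im\xi)^T,\qquad\|Df_2(v_0)[\xi]\|^2=2\|(1-v_0v_0^T)\im\xi\|^2.
\]
By~\eqref{eq:basis} and~\eqref{eq:hslower}, the squared norm of the modified gradient is
\[
2\sigma^2\sum_\alpha\|(1-v_0v_0^T)(\im R)X_\alpha v_0\|^2\ge\frac1{N^2}\Big(\frac{bN}\eta-\frac1{\eta^2}\Big)\ge\frac1{4u^2}.
\]
This proves~\eqref{eq:gradient} for $f_2$.

\emph{Step 3: Conclusion.} By~\eqref{eq:gradient}, there is $\delta=\delta(a,p)>0$ such that $\|\nabla f\|^2\ge\delta$ on $\mathcal E\cap\{\|f\|\le\delta\}$. Put $\Theta=\ee[1_{\mathcal A}\|f\|^2]$. Markov's inequality and~\eqref{eq:hermite} give
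\[
\delta\Big(\frac{3p}4-\frac\Theta{\delta^2}\Big)\le j\Theta+\frac Cj.
\]
Choosing $j$ with $C/j\le\delta p/4$ yields $\Theta\ge\delta p/(2j+2/\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type} for $c=0$]
For almost every $E$, the function $G$ almost surely has a finite nontangential limit at $E$. Then $\eta G'(E+i\eta)\to0$ by Cauchy's inequality. So $F\to0$ on the event $\{\im G(E+i0)>0\}$, and by Theorem~\ref{thm:hyp} this event has probability zero. By Fubini's theorem, $\mu_1$ is almost surely singular.

Next, let $\mathcal Z=\{E:\int(\lambda-E)^{-2}d\mu_1(\lambda)<\infty\}$. For $E\in\mathcal Z$, dominated convergence gives
\[
F(z)=\frac{\int(\lambda-z)^{-2}\,d\mu_1}{\int|\lambda-z|^{-2}\,d\mu_1}\to1\qquad(\eta\downarrow0).
\]
Thus $\pp(E\in\mathcal Z)=0$ for every $E$, and $\mathcal Z$ is almost surely a Lebesgue null set. We use two facts about the spectral measure of $\delta_1$ for $H+s\,\delta_1\delta_1^T$, both from~\cite{SimonWolff}. For $s\ne0$ its atoms lie in $\mathcal Z$, and for almost every $s$ it gives no mass to a given Lebesgue null set. Hence, for some fixed $s$, this measure almost surely has no atoms. The laws of $H+s\,\delta_1\delta_1^T$ and $H$ are equivalent, so $\mu_1$ almost surely has no atoms either. By symmetry, both conclusions hold for every $\mu_x$.
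\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Let $L(\eta)$ be the integral in the statement. Jensen's inequality gives $\eta/\|(H-z)\delta_1\|^2\le\im G(z)\le1/\eta$. Hence $\ee|\log\im G(z)|\le C\log(2/\eta)$ for $E$ in the support of $\chi$ and $\eta\le1$. Since $\im G$ is harmonic, $\Delta\log\im G=-|F|^2/\eta^2$. Integrating by parts in $E$, we find
\[
L''(\eta)=-\frac1{\eta^2}\int\chi(E)\,\ee|F(E+i\eta)|^2\,dE+O\big(\log(2/\eta)\big).
\]
By Theorem~\ref{thm:hyp} with $p=1$, the integral lies in $[\epsilon,1-\epsilon]$ for $\eta\le\eta_0$. Integrating twice from $\eta_0$ gives
\[
(1-\epsilon)\log\eta-C\le L(\eta)\le\epsilon\log\eta+C.\qedhere
\]
\end{proof}

\appendix
\section{Proofs for the Mean-Field Regime}\label{sec:meanfield}
Here we prove Theorem~\ref{thm:deloc} for $c\le-1$. The weights $\tau_r=t_r/Z_n^2$ are nondecreasing in $r$ and satisfy $\sum_{r\le n}\tau_r(1+N_r^{-1})=1$. In particular $\tau_n\ge1/(2n+2)$. With $k=\lceil\sqrt n\rceil$, we decompose in law
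\[
H_n/Z_n=A+\Phi(n^{-2}),\qquad A=A_0+W.
\]
The matrix $A_0$ consists of the layers $r\le k$. The matrix $W$ consists of the remaining layers, with weights $\tau_r'=\tau_r-n^{-2}\delta_{rn}$. Since $\sum_{r\le k}\tau_r\le(k+1)/(n+1)$, the total weight $T=\sum_{r>k}\tau'_r\le1$ tends to $1$. For the same reason, the averaged eigenvalue measure $\nu_0$ of $A_0$ tends weakly to the point mass at $0$. Let $m_{sc}$ be the Stieltjes transform of the semicircle law, extended continuously to the real axis.

\begin{lemma}\label{lem:semicircle}
With overwhelming probability, $S_A(z)=m_{sc}(z)+o(1)$ uniformly for $z\in\rect_2$ with $\eta\ge n^{-3}$.
\end{lemma}
\begin{proof}
We use Gaussian integration by parts and subordination in the manner of~\cite{HT}. As a function of the underlying standard Gaussians, $S^B(z)$ is Lipschitz with constant $C\eta^{-2}|B|^{-1/2}$. By Gaussian concentration and a union bound over a grid, it suffices to treat $\bar m=\ee S_A(z)$. By symmetry $\ee S^B=\bar m$ for every block, so also $\ee|S^B-\bar m|\le C\eta^{-2}|B|^{-1/2}$.

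Put $w=z+T\bar m$ and $R_0=(A_0-w)^{-1}$. Then $R=R_0-R_0(W+T\bar m)R$. Integrating by parts in $W$ and summing over the blocks $B$ of each level $r$, we get
\[
\ee\tr R_0(W+T\bar m)R=\sum_{r>k}\tau_r'\sum_B\ee\Big[(\bar m-S^B)\tr R_01_BR-N_r^{-1}\tr R_01_BR1_BR\Big].
\]
The right side is $O(N\eta^{-4}N_k^{-1/2})$. Hence
\[
\bar m=\int\frac{d\nu_0(\lambda)}{\lambda-w}+\varepsilon,\qquad|\varepsilon|\le Cn^{12}2^{-\sqrt n/2}=o(\eta).
\]
It follows that $w-T\int(\lambda-w)^{-1}d\nu_0=z+T\varepsilon\in\cp$. As in~\eqref{eq:sub}, this implies that $T\int|\lambda-w|^{-2}d\nu_0<1$ and that $w$ is bounded.

Consider any subsequence along which $z\to z_\infty$ and $w\to w_\infty$. The last integral bound forces $|w_\infty|\ge1$. Together with the Cauchy-Schwarz inequality, it also gives $\int(\lambda-w)^{-1}d\nu_0\to-1/w_\infty$. Thus $z_\infty=w_\infty+1/w_\infty$ with $|w_\infty|\ge1$ and $\im w_\infty\ge0$. This identifies $\lim\bar m=-1/w_\infty$ as $m_{sc}(z_\infty)$, and the uniform convergence follows.
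\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deloc} for $c\le-1$]
Choose $a<2$ with $I\subset(-a,a)$. By Lemma~\ref{lem:semicircle}, there is $\kappa>0$ such that, with overwhelming probability, $A$ satisfies the hypothesis of Proposition~\ref{prop:step} for every $t\in[n^{-2}/2,n^{-2}]$. Take $\ell=n$ and $\eta_*=n^3/N$. For $t=n^{-2}$, the bound $\im G_0(x;w)\le1/(\kappa t)$ gives
\[
|\psi_\lambda(x)|^2\le\eta_*\im G_t(x;\lambda+i\eta_*)\le Cn^5/N\qquad(\lambda\in I).
\]

For the local statistics, take $t=n^{-2}-N^{-1/2}$ and $A'=A+\Phi(t)$. We average the estimate of Proposition~\ref{prop:step} over $x$, and use Lemma~\ref{lem:semicircle} and $|w(z)-z|\le1/n$. This shows that $S_{A'}=m_{sc}+o(1)$ uniformly on $\rect_a\cap\{\eta\ge\eta_*\}$, with overwhelming probability. On this event, intersected with $\{\|A'\|\le N\}$, the matrix $A'$ is regular at every $E\in I$ with $\delta=1/10$. For the remaining time $N^{-1/2}$, \eqref{eq:sub} and~\eqref{eq:lift} give $\pi\rho_{A'}=\im m_{sc}(E)+o(1)$. Since $H_n/Z_n$ has the law of $A'$ plus an independent $\Phi(N^{-1/2})$, Corollary~\ref{cor:lsy} completes the proof.
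\end{proof}

\end{document}
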